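\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\Dk}{{\mathcal D}}
\newcommand{\Mk}{{\mathcal M}}
\newcommand{\Pk}{{\mathcal P}}
\newcommand{\Rk}{{\mathcal R}}
\newcommand{\Sk}{{\mathcal S}}
\newcommand{\Tk}{{\mathcal T}}
\newcommand{\Zk}{{\mathcal Z}}
\newcommand{\pp}{{\mathfrak p}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\om}{\omega}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wtil}{\widetilde}
\newcommand{\id}[1]{\langle #1\rangle}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Int}{int}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
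\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Expansion maps and local complexity]{On expansion maps of substitution tilings with and without finite local complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to taking powers, which linear maps of $\R^d$ are expansions of substitution tilings of infinite local complexity, and which ones force finite local complexity (FLC). There are finitely many prototiles up to translation; they may be fractal and disconnected, and the expansion need not be diagonalizable. After roots of unity have been removed by passing to a power, there are three cases. If the Perron condition on the eigenvalues fails, then there is no substitution tiling. If it holds and the eigenvalues are simple and Galois conjugate to each other, then every primitive substitution tiling has FLC, and so does every other tiling by the same prototiles. In all the remaining cases a power of the map is the expansion of a repetitive substitution tiling without FLC.
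\end{abstract}

\maketitle

\section{Introduction}

A substitution tiling of $\R^d$ comes with an expanding linear map $Q$, and much of the theory is concerned with reading off properties of the tiling from the eigenvalues of $Q$. The first problem of this kind, which goes back to Thurston \cite{Thur}, is to decide which maps occur. On the line the answer is given by the Perron numbers \cite{Lind}. For planar similarities, complex Perron numbers are necessary \cite{Thur}, and Kenyon's construction \cite{Ken96} realizes their high powers (see the comments in \cite{KS}). Kenyon and Solomyak \cite{KS} proved that a diagonalizable expansion satisfies the \emph{Perron condition}: its eigenvalues are algebraic integers, and a Galois conjugate of an eigenvalue $\lam$ of modulus at least $|\lam|$ is again an eigenvalue, of at least the same multiplicity. The non-diagonalizable case was settled by Kwapisz \cite{Kwa}. These necessary conditions were obtained for tilings of finite local complexity (FLC). That assumption enters at the first step, where it provides a finitely generated group of translations and a Lipschitz ``address map.''

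It has long been known that FLC can fail, even with finitely many prototiles up to translation \cite{Ken92,Danzer,FraRob}; see \cite{FraSa} for a general framework. In the examples, tiles slide past each other along ``fault lines.'' Kenyon \cite{KenRig} related infinite local complexity in the plane to long segments in the tile boundaries, and a detailed analysis for axis-parallel polygonal tiles has recently appeared in \cite{DGGM}. Lee and Solomyak \cite{LS} developed the ergodic theory of substitution tilings without FLC. Their main spectral results require additional hypotheses, namely, that the eigenvalues of $Q$ be algebraic integers, or that the tiling be ``rigid,'' and they asked whether the first of these is always satisfied.

In this paper we address the two problems that lie behind their question. Which maps are expansions when FLC is not assumed? For which of them can FLC actually fail? We solve both problems in every dimension, up to replacing $Q$ by a power (Theorem~\ref{th-main}). Such a replacement lets us assume that no two conjugates of eigenvalues differ by a root of unity. We prove that the Perron condition is then necessary, with no assumption on the tiling or on the Jordan form of $Q$. We prove further that FLC is \emph{automatic} for primitive substitutions when the eigenvalues of $Q$ are simple and conjugate to each other. In fact, the prototiles can then meet in only finitely many ways, in any tiling whatsoever. For every other Perron map, a power is the expansion of a repetitive tiling without FLC. Thus infinite local complexity is possible precisely when the spectrum of $Q$ splits into two parts which satisfy the Perron condition separately.

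It follows that the question from \cite{LS} has a positive answer (Corollary~\ref{cor-int}). It also follows that, for such maps with simple conjugate eigenvalues, the equivalence of the Pisot family condition, the Meyer property and the absence of weak mixing requires neither FLC nor rigidity as a hypothesis (Corollary~\ref{cor-Pisot}). On the other hand, some maps are expansions only of tilings without FLC (Example~\ref{ex-Jordan}).

Let us indicate the method, together with the plan of the paper. As in \cite{Thur,KS}, we apply a field automorphism to the coordinates of the tiles and rescale, which produces a self-affine function $H$ on $\R^d$. Under FLC this function is continuous. In our setting it may jump across a dense family of faults, and the work consists in controlling these jumps. Section~\ref{sec-prelim} contains definitions and the statement of the main theorem. In Section~\ref{sec-pert} we show that if one part of a patch can move slightly relative to the rest, then its indicator function is annihilated by a product of directional derivatives. Here we use an argument of Kari and Szabados \cite{KSz}. In Section~\ref{sec-fault} we attach invariant ``fault spaces'' to the points of a patch; they replace the faces of a polytope. Section~\ref{sec-eigen} is the core of the paper. There we follow the singularities of $H$ along a smallest fault space and deduce the Perron condition. The most delicate case is that of two conjugates of equal modulus. Automatic FLC is proved in Section~\ref{sec-FLC}, and tilings without FLC are constructed in Section~\ref{sec-ex}. An auxiliary existence statement is deferred to the Appendix.

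\section{Preliminaries}\label{sec-prelim}

\subsection{Tilings and tile-substitutions}

We mostly follow the terminology of \cite{LS}. The \emph{prototiles} are finitely many non-empty compact sets $A_1,\ldots,A_\kappa\subset\R^d$, each the closure of its interior. A \emph{tile} is a translate $T=A_i+x$, labelled by its \emph{type} $i$; we call $x(T):=x$ its \emph{position}. A \emph{patch} is a finite set of tiles with disjoint interiors, and a \emph{tiling} is a set of tiles with disjoint interiors which covers $\R^d$. We write $B_r$ for the open ball of radius $r$ about the origin. By comparing volumes, we can fix $K\in\N$ such that at most $K$ tiles of any patch meet a given closed ball of radius one.

A tiling has \emph{FLC} if the vectors $x(T)-x(T')$, taken over its pairs of intersecting tiles, form a finite set. This is equivalent to the usual definition by patches of bounded size. We say that \emph{the prototiles have FLC} if these vectors form a finite set when all tilings by the prototiles are taken together. A tiling is \emph{repetitive} if the translates of each of its patches occur in it relatively densely. The set of \emph{return vectors} of a tiling $\Tk$ is
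\[
\Xi(\Tk)=\{x(T)-x(T'):\ T,T'\in\Tk \mbox{ have the same type}\}.
\]

Let $Q$ be an \emph{expansive} linear map, that is, all its eigenvalues lie outside the closed unit disk. A \emph{tile-substitution} with expansion $Q$ is given by finite sets of \emph{digits} $\Dk_{ij}\subset\R^d$ such that
\begin{equation}\label{eq-til}
QA_j=\bigcup_{i\le\kappa}\ \bigcup_{u\in\Dk_{ij}}(A_i+u),\qquad j\le\kappa,
\end{equation}
where the tiles on the right have disjoint interiors. We let $\om(A_j+x)$ be the patch of tiles $A_i+u+Qx$, $u\in\Dk_{ij}$, and extend $\om$ to patches and tilings. A \emph{substitution tiling} is a tiling with $\om(\Tk)=\Tk$. It is \emph{primitive} if the matrix $(\#\Dk_{ij})$ is primitive. In this case $\Vol(\partial A_i)=0$ for all $i$, with or without FLC \cite{Prag}.

We call $\om$ \emph{centred} if it is primitive, $0\in\Int A_1$, and $0\in\Dk_{11}$. Then
\[
\Tk=\bigcup_{n\ge0}\om^n(A_1)
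\]
is a repetitive substitution tiling, which we call \emph{the tiling of $\om$}. The positions of its tiles belong to the countable group $M$ generated by the sets $Q^n\Dk_{ij}$, $n\ge0$. The sets $Q^{-n}T$, $T\in\Tk$, are the \emph{tiles of level $-n$}. A point is \emph{generic} if it does not lie on the boundary of a tile of level $-n$ for any $n\ge0$. Almost every point is generic.

Any tile-substitution gives rise to a centred one, whose expansion is a power of $Q$. Indeed, on a minimal non-empty set of types closed under $\om$ the substitution matrix is irreducible, so a power of $\om$ is primitive on a subset of these types. (No types are lost if $\om$ is primitive.) For a large $n$, the patch $\om^n(A_1)$ has a tile $A_1+u$ in the interior of $Q^nA_1$. It remains to translate $A_1$ so that the fixed point of $x\mapsto Q^{-n}(x+u)$ moves to the origin.

\subsection{Perron maps}

Denote by $m(\gamma)$ the algebraic multiplicity of $\gamma\in\C$ as an eigenvalue of $Q$, so that $m(\gamma)=0$ if $\gamma$ is not an eigenvalue.

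\begin{defi}
Let $Q$ be an expansive linear map.

(a) Consider the finite set consisting of the eigenvalues of $Q$ and of the Galois conjugates of those which are algebraic. We call $Q$ \emph{non-degenerate} if no ratio of two distinct elements of this set is a root of unity.

(b) We call $Q$ a \emph{Perron map} if every eigenvalue $\lam$ is an algebraic integer, and $m(\gamma)\ge m(\lam)$ for every conjugate $\gamma$ of $\lam$ with $|\gamma|\ge|\lam|$.

(c) A Perron map is \emph{indecomposable} if its eigenvalues are simple and pairwise conjugate, and \emph{decomposable} otherwise.
\end{defi}

Every expansive map has a non-degenerate power. If $Q$ is non-degenerate, then $\gamma\mapsto\gamma^n$ is injective on the set in (a). Hence $Q^n$ is non-degenerate, and it is Perron, or indecomposable, if and only if $Q$ is. We can now state the main result.

\begin{theorem}\label{th-main}
Let $Q$ be a non-degenerate expansive linear map of $\R^d$.

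{\rm (i)} If $Q$ is not a Perron map, then no power of $Q$ is the expansion of a tile-substitution.

{\rm (ii)} If $Q$ is an indecomposable Perron map, then some power of $Q$ is the expansion of a primitive tile-substitution. For every primitive tile-substitution with expansion $Q^n$, $n\ge1$, the prototiles have FLC.

{\rm (iii)} If $Q$ is a decomposable Perron map, then some power of $Q$ is the expansion of a repetitive primitive substitution tiling without FLC.
\end{theorem}

\subsection{Local periods}

Let $\K$ be either $\C$ or the field $\C_p$, the completed algebraic closure of $\Q_p$. Let $f$ be a measurable function, defined near a point $u_0$ of a Euclidean space, with values in a compact subset of $\K^m$. We say that $f$ is \emph{affine along a subspace} $E$, with \emph{slope} $\Lam$, if
\[
f(u+w)=f(u)+\Lam w
\]
for all small $w\in E$ and a.e.\ $u$ in a fixed neighbourhood of $u_0$. Here $\Lam:E\to\K^m$ is real-linear if $\K=\C$, and $\Lam=0$ if $\K=\C_p$. There is a largest such subspace, which we denote by $E(f)$.

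\begin{lemma}\label{lem-per}
For every small $r>0$ there is $\eps>0$ with the following property. If $|t|<\eps$ and $f(u+t)=f(u)+\eta$ for a.e.\ $u\in u_0+B_r$, then $t\in E(f)$ and $\eta=\Lam t$.
\end{lemma}

\begin{proof}
Let $u_0=0$, and decrease $r$ so that $f$ is affine along $E(f)$ on $B_{2r}$. Suppose that there are counterexamples $t_k\to0$. Subtracting their components in $E(f)$, we may assume that $0\ne t_k\perp E(f)$ and that $f(\cdot+t_k)-f$ is a.e.\ constant on $B_{r/2}$. We may also assume that $t_k/|t_k|\to w$. For $|s|<r/4$, the vector $sw$ is a limit of integer multiples of $t_k$. Translation is continuous in measure, so $f(\cdot+sw)-f$ is a.e.\ equal to a constant $\eta(s)$ on $B_{r/4}$. The function $\eta$ is continuous and additive near $0$. Hence it is linear if $\K=\C$, and it vanishes if $\K=\C_p$, which is totally disconnected. Thus $w\in E(f)$, a contradiction.
\end{proof}

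\section{Small perturbations of patches}\label{sec-pert}

No substitution is involved in this section. Let $\Rk=\R[\partial_1,\ldots,\partial_d]$ be the ring of differential operators with constant coefficients, acting on distributions. For $v\in\R^d$ we write $\partial_v$ for the directional derivative, and $\tau_vf=f(\cdot+v)$. Given a subspace $W\subset\R^d$, let $\id{W}$ be the ideal generated by the $\partial_w$, $w\in W$, and put
\[
\Sigma_W=\{\partial_{v_1}\cdots\partial_{v_k}:\ k\ge0,\ v_1,\ldots,v_k\notin W\}.
\]
An element of an $\Rk$-module is \emph{$W$-torsion} if it is annihilated by a member of $\Sigma_W$. Such elements form a submodule. Our goal is the following statement.

\begin{prop}\label{prop-split}
Fix the prototiles, a subspace $W$, an operator $D_0\in\Sigma_W$, and $s_0\in\N$. There exist a finite symmetric set $\Phi\subset\R^d$, an operator $P\in\Sigma_W$, and $\rho>0$, with the following property. Let $S_1,\ldots,S_s$, with $s\le s_0$, be tiles meeting $B_1$, which are allowed to overlap, and let $c_j=\pm1$. Suppose that
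\[
D_0\sum_{j=1}^s c_j\one_{S_j}=0\quad\mbox{on } B_1.
\]
If $C\subset\{1,\ldots,s\}$ is such that $x(S_j)-x(S_{j'})\notin\Phi+W$ for all $j\in C$, $j'\notin C$, then
\[
P\sum_{j\in C}c_j\one_{S_j}=0\quad\mbox{on } B_\rho.
\]
\end{prop}

We will use the fact that the functions involved take integer values. Derivatives destroy this property, so we replace them by differences. For $D=\partial_{v_1}\cdots\partial_{v_k}$ and $h>0$ put
\[
D_h=(\tau_{hv_1}-1)\cdots(\tau_{hv_k}-1).
\]
Then $h^{-k}D_hf$ is the convolution of $Df$ with a probability measure supported in a ball of radius $O(h)$. In particular, $h^{-k}D_hf\to Df$ as $h\to0$.

\begin{lemma}\label{lem-transport}
Let $f_1,\ldots,f_s$ be distributions, $|t_j|\le\eps$, and $u(\theta)=\sum_j\tau_{\theta t_j}f_j$. Let $P\in\Rk$, and suppose that $P\sum_j\partial_{t_j}^nf_j=0$ on $B_\rho$ for all $n\ge n_0$. Then $(d/d\theta)^{n_0}Pu(\theta)=0$ on $B_{\rho-s\eps}$ for $0\le\theta\le1$.
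\end{lemma}

\begin{proof}
The distribution $(d/d\theta)^{n_0}Pu(\theta)$ is annihilated by $\prod_j(d/d\theta-\partial_{t_j})$, and at $\theta=0$ it vanishes on $B_\rho$ together with all its $\theta$-derivatives. We solve the $s$ transport equations one after another, losing at most $\eps$ of the radius each time.
\end{proof}

The next lemma is a local form of a result of Kari and Szabados \cite{KSz}. We repeat their proof in order to keep track of the domain.

\begin{lemma}\label{lem-KSz}
Let $g$ be an integer-valued measurable function with $|g|\le A\in\N$. Suppose that $\sum_{i=1}^Lc_i\tau_{u_i}g=0$ on $B_\rho$, where $c_i=\pm1$ and $|u_i|\le\eps$. Then, with $q=(LA)!$ and a constant $c=c(L,A)$,
\[
\prod_{i=2}^L\bigl(\tau_{q(u_i-u_1)}-1\bigr)g=0\quad\mbox{on }B_{\rho-c\eps}.
\]
\end{lemma}

\begin{proof}
Put $\mu_n=\sum_ic_i\tau_{nu_i}$. For a prime $p$ we have $\mu_{np}\equiv\mu_n^p$ modulo $p$, while $|\mu_{np}g|\le LA$. So if $p>LA$ and $\mu_ng=0$ on a ball, then $\mu_{np}g=0$ on the concentric ball whose radius is smaller by $np\eps$. All prime factors of $1+jq$ exceed $LA$. Therefore, on a ball of radius $\rho-O(\eps)$,
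\[
\sum_ic_i\tau_{u_i}(\tau_{qu_i})^jg=\mu_{1+jq}\,g=0,\qquad j=0,\ldots,L-1.
\]
Combine these equations, using the coefficients of the polynomial $\prod_{i\ge2}(X-\tau_{qu_i})$. Only the term with $i=1$ survives, and this is the claim.
\end{proof}

\begin{lemma}\label{lem-seq}
Let $f_1,\ldots,f_s$ be bounded integer-valued measurable functions, $W$ a subspace, and $D_0\in\Sigma_W$. Let $t^{(k)}=(t_j^{(k)})_{j\le s}\to0$ in $(\R^d)^s$, and suppose that
\[
D_0\sum_j\tau_{t_j^{(k)}}f_j=0\quad\mbox{on }B_1\quad\mbox{for all } k.
\]
Then the following holds for $t=t^{(k)}$ when $k$ is large. If $C$ is a $W$-class, that is, an equivalence class of the relation $t_j-t_{j'}\in W$, then the germs at the origin of
\begin{equation}\label{eq-moments}
\sum_{j\in C}\partial_{t_j}^nf_j,\qquad n\ge0,
\end{equation}
are $W$-torsion.
\end{lemma}

\begin{proof}
We use induction on $\dim W$; for $W=\{0\}$ the argument below does not call on the inductive hypothesis. It is enough to treat subsequences along which the $W$-classes do not depend on $k$. Let $\Mk$ be the $\Rk$-module generated by the germs of the $f_j$ at the origin. Since $\Rk$ is Noetherian, the relations between these generators are finitely generated, so all of them hold on one ball $B_\rho$, $\rho\le1$. Each of the finitely many steps below shrinks the ball by $O(h+|t|)$. We take $h$ small and $k$ large, so that all the identities hold on $B_{\rho/2}$.

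{\em Step 1: a uniform annihilator.} Let $\pp_1,\ldots,\pp_l$ be the associated primes of $\Mk$ (see \cite[Ch.~3]{Eis}), and let $L_i=\{v:\partial_v\in\pp_i\}$. Let $\Mk'$ be the submodule of elements which are $L_i$-torsion for every $i$ with $L_i\subsetneq W$. For such $i$ we have $D_0\in\Sigma_{L_i}$, and a $W$-class is a union of $L_i$-classes. So, by induction, the germs \eqref{eq-moments} lie in $\Mk'$ for large $k$.

An element whose annihilator is $\pp_i$ is not $L_i$-torsion. Hence every associated prime of $\Mk'$ is one of the $\pp_i$ with $L_i=W$ or $L_i\not\subset W$. It therefore contains either $\id W$ or some $\partial_v$ with $v\notin W$. A power of the product of the associated primes annihilates $\Mk'$. Thus there are $N\in\N$ and a multiple $D\in\Sigma_W$ of $D_0$, independent of $k$, with
\[
D\,\id{W}^N\Mk'=0 .
\]

{\em Step 2: motion along $W$ has no effect.} For a $W$-class $C$ and $j\in C$, write $t_j=t_C+w_j$, with $t_C\in W^\perp$ and $w_j\in W$. Put
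\[
e_n=\sum_{j\in C}\partial_{w_j}^nf_j,\qquad u(\theta)=\sum_{j\in C}\tau_{\theta w_j}f_j .
\]
By the binomial formula, the germs $e_n$ generate the same module as the germs \eqref{eq-moments}, so they lie in $\Mk'$. They satisfy the linear recurrence with characteristic polynomial $\prod_{j\in C}(X-\partial_{w_j})$, whose non-leading coefficients belong to $\id W$. Hence $De_n=0$ for $n\ge Ns$. By Lemma~\ref{lem-transport}, $Du(\theta)$ is a polynomial in $\theta\in[0,1]$, and then so is $D_hu(\theta)$. But $D_hu(\theta)$ is a bounded integer-valued function for each $\theta$, so it does not depend on $\theta$. Letting $h\to0$ and differentiating in $\theta$, we get
\begin{equation}\label{eq-en}
De_n=0\quad\mbox{for all } n\ge1 .
\end{equation}
Moreover, put $g_C=D_h\sum_{j\in C}f_j$. This function does not depend on $k$, and it is bounded uniformly in $h$. Since $D_hu(1)=g_C$, the hypothesis gives
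\begin{equation}\label{eq-gC}
\sum_C\tau_{t_C^{(k)}}\,g_C=0\quad\mbox{for all large }k.
\end{equation}

{\em Step 3: elimination.} Let $C_1,\ldots,C_r$ be the $W$-classes. For each $k$ the vectors $t_C^{(k)}$ are distinct, and they tend to zero. So, if $k_1<\dots<k_r$ increase fast enough, the $r!$ sums $\sum_it^{(k_i)}_{C_{\pi(i)}}$, indexed by permutations $\pi$, are distinct. By \eqref{eq-gC} and Cramer's rule, each $g_C$ is annihilated by $\det\bigl(\tau_{t_{C_j}^{(k_i)}}\bigr)_{i,j}$. This is a signed sum of $r!$ translations by distinct vectors of $W^\perp$. Lemma~\ref{lem-KSz} yields
\[
\prod_{i=2}^{r!}(\tau_{v_i}-1)\,g_C=0,
\]
where the vectors $v_i\in W^\perp\setminus\{0\}$ do not depend on $h$ and tend to zero as $k_1\to\infty$. Divide by $\prod|v_i|$ and pass to a limit along which the directions of the $v_i$ converge. We obtain $D'\in\Sigma_W$, independent of $h$, with $D'g_C=0$. Letting $h\to0$ gives $D'De_0=0$. Together with \eqref{eq-en}, this proves the lemma.
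\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-split}]
There are finitely many choices of $s$, of the types and of the signs, and the positions range over a bounded set. We may enlarge $\Phi$, multiply $P$ by further factors, and decrease $\rho$. So, by compactness, it suffices to treat positions in a neighbourhood of a fixed tuple $(x_j)$. Let $f_j$ be $c_j$ times the indicator function of the $j$-th tile placed at $x_j$. Then $c_j\one_{S_j}=\tau_{t_j}f_j$ with $t_j$ small. Take $\Phi=\{x_j-x_{j'}\}$, so that a set $C$ as in the proposition is a union of $W$-classes. By Lemma~\ref{lem-seq}, the germs \eqref{eq-moments} are $W$-torsion if the neighbourhood is small enough. The $W$-torsion submodule of $\Mk$ is finitely generated, hence it is annihilated by a single $P\in\Sigma_W$. The resulting relations hold on a fixed ball, and it remains to apply Lemma~\ref{lem-transport} with $n_0=0$.
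\end{proof}

\section{Fault spaces}\label{sec-fault}

In this section and the next two, $\om$ is a centred tile-substitution with a non-degenerate expansion $Q$, and $\Tk$ is its tiling, unless stated otherwise. ``Invariant subspace'' means $Q$-invariant subspace.

\begin{defi}
Let $f$ be the germ, at some point, of a bounded integer-valued measurable function, and let $W$ be an invariant subspace. We call $f$ \emph{$W$-negligible} if it is annihilated by an ideal of the form
\begin{equation}\label{eq-J}
J=\id{W_1}\cdots\id{W_k},\qquad k\ge0,\quad W_i \mbox{ invariant},\quad W_i\not\subset W .
\end{equation}
Otherwise $f$ is \emph{$W$-essential}. We say that $W$ is a \emph{fault space} of $f$ if it is minimal among the invariant subspaces for which $f$ is essential.
\end{defi}

A non-zero germ is $\R^d$-essential, so it has a fault space. For instance, if $Q$ is a dilation and $f$ is the indicator function of a cube, then the fault space at a point of an open face is the direction of that face. Negligibility is preserved by sums, by translations, and by composition with $Q^{\pm1}$. If a function is $W$-negligible at a point, then it is so at all nearby points.

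\begin{lemma}\label{lem-germ}
Let $f$ be a germ as above, and $W$ an invariant subspace.

{\rm (i)} If $P\in\Sigma_W$ and $P(f\circ Q^{-n})=0$ for infinitely many $n\ge0$, then $f$ is $W$-negligible.

{\rm (ii)} If $W$ is a fault space of $f$, then $\id{W}Jf=0$ for some $J$ as in \eqref{eq-J}.
\end{lemma}

\begin{proof}
We may assume that $f\ne0$. Let $\pp_1,\ldots,\pp_l$ be the minimal primes over the annihilator of $f$ in $\Rk$, and let $V_i$ be the largest invariant subspace with $\id{V_i}\subset\pp_i$. Then $\prod_i\id{V_i}^Nf=0$ for some $N$. On the other hand, if \eqref{eq-J} annihilates $f$, then each $\pp_i$ contains one of its factors. So $f$ is $W$-negligible if and only if no $V_i$ is contained in $W$.

(i) Fix $i$. By the chain rule, some factor $\partial_v$ of $P$ satisfies $\partial_{Q^{-n}v}\in\pp_i$ for infinitely many $n$. If a linear functional $\ell$ vanishes on the subspace $\{u:\partial_u\in\pp_i\}$, then the linear recurrence sequence $\ell(Q^{-n}v)$ has infinitely many zeros. No ratio of two of its distinct characteristic roots is a root of unity, so it vanishes identically, by the Skolem--Mahler--Lech theorem \cite[Ch.~2]{EPSW}. Hence $v\in V_i$, and $V_i\not\subset W$.

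(ii) The germ $f$ is $V_i$-essential for each $i$, so no $V_i$ is strictly contained in $W$. Put $J=\prod_{V_i\not\subset W}\id{V_i}^N$. Then a power of $\id W$ annihilates $Jf$ on some ball. The ideal $J$ is generated by finitely many products $D$ of directional derivatives. For $w\in W$, the integer-valued function $D_hf$ is annihilated by a power of $\partial_w$ on a slightly smaller ball. It is thus a polynomial, and hence a constant, on almost every line parallel to $w$. Letting $h\to0$, we get $\partial_wDf=0$.
\end{proof}

The next proposition says that a singularity persists along its fault space, and that the tiles which carry it are lined up.

\begin{prop}\label{prop-pin}
Let $U$ be the union of the tiles of a patch $\Pk$, and let $W$ be a fault space of the germ of $\one_U$ at $x$. There exist $K_1\in\N$ and a neighbourhood $O$ of $x$ in $x+W$ such that

{\rm (i)} $\one_U$ is $W$-essential at every point of $O$;

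{\rm (ii)} for every large $n$, the set $Q^nO$ is covered by tiles of $\om^n(\Pk)$ whose positions lie in at most $K_1$ cosets of $W$.
\end{prop}

\begin{proof}
Take $J$ from Lemma~\ref{lem-germ}(ii). If $O$ is small, then on a fixed ball about $x$ we have
\begin{equation}\label{eq-inv}
J(\tau_w\one_U-\one_U)=0\quad\mbox{whenever }x+w\in O .
\end{equation}
This implies (i). Choose $v_i\in W_i\setminus W$, and put $D_0=\prod_i\partial_{v_i}\in\Sigma_W$. Let $\Phi$ and $P$ be given by Proposition~\ref{prop-split} with $s_0=2K$. Since the $W_i$ are invariant, \eqref{eq-inv} implies that for all large $n$ and all $x'\in O$,
\begin{equation}\label{eq-two}
D_0\bigl(\one_{Q^n(U-x')}-\one_{Q^n(U-x)}\bigr)=0\quad\mbox{on }B_1 .
\end{equation}
Write each of the two indicator functions on $B_1$ as a sum over at most $K$ tiles, taken from $\om^n(\Pk)-Q^nx'$ and from $\om^n(\Pk)-Q^nx$ respectively. Join two of these tiles by an edge if their positions differ by an element of $\Phi+W$. Call a tile of the first sum \emph{linked} if a path joins it to a tile of the second sum. Since $Q^n(x'-x)\in W$, the linked tiles come from tiles of $\om^n(\Pk)$ with positions in at most $K_1=K(1+\#\Phi)^{2K}$ cosets of $W$. These cosets depend on $n$, but not on $x'$.

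Suppose that, for some $x'\in O$, no linked tile contains the origin. Proposition~\ref{prop-split}, applied to the set of unlinked tiles of the first sum, shows that $P$ annihilates the germ of $\one_{Q^n(U-x')}$ at the origin. By \eqref{eq-two}, $PD_0$ annihilates the germ of $\one_U\circ Q^{-n}$ at $Q^nx$. By Lemma~\ref{lem-germ}(i) this happens for finitely many $n$ only, which proves (ii).
\end{proof}

\section{Eigenvalues of the expansion map}\label{sec-eigen}

\subsection{Lifted tilings}\label{sub-lift}

Let $\K=\C$ or $\C_p$. Let $\Gamma$ be a linear map of $\K^m$ whose eigenvalues have absolute value greater than one, and let $a:\R^d\to\K^m$ be an additive map, in general discontinuous, with $aQ=\Gamma a$. Put $\wh Q=Q\times\Gamma$. By the contraction principle, there are unique non-empty compact sets $\wh A_j\subset\R^d\times\K^m$ such that
\[
\wh Q\wh A_j=\bigcup_{i\le\kappa}\ \bigcup_{u\in\Dk_{ij}}\bigl(\wh A_i+(u,a(u))\bigr),
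\]
and $\wh A_j$ projects onto $A_j$. The \emph{lift} of a tile $T=A_i+x$ is $\wh T=\wh A_i+(x,a(x))$, and the lift of $Q^{-n}T$ is $\wh Q^{-n}\wh T$. Let
\[
G=\bigcup_{T\in\Tk}\wh T,\qquad G(x)=\{y:(x,y)\in G\}.
\]
The set $G$ is closed, it is bounded over bounded sets, and $\wh QG=G$. The diameters of the lifts of level $-n$ tend to zero. Hence $1\le\#G(x)\le K$ for all $x$, and $G(x)$ consists of a single point $H(x)$ when $x$ is generic. Explicitly, if $T_n\in\Tk$ contains $Q^nx$, then
\begin{equation}\label{eq-H}
H(x)=\lim_{n\to\infty}a\bigl(Q^{-n}x(T_n)\bigr).
\end{equation}
We have $HQ=\Gamma H$ a.e., and for tiles $T$ and $T+z$ of $\Tk$ of the same type,
\begin{equation}\label{eq-equiv}
G(x+z)=G(x)+a(z),\qquad x\in\Int T .
\end{equation}
Under FLC, $H$ is the continuous function used in \cite{Thur,KS}. The following lemma is a measurable version of an argument from \cite[Section~3]{KS}. In it, $E(H)$ and the slope $\Lam$ are taken at the origin.

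\begin{lemma}\label{lem-span}
The subspace $E(H)$ is invariant, $\Lam Q=\Gamma\Lam$, and $H(\cdot+w)=H+\Lam w$ a.e.\ on $\R^d$ for every $w\in E(H)$. Moreover, $E(H)$ is spanned by vectors $z\in E(H)$ such that $a(z)=\Lam z$.
\end{lemma}

\begin{proof}
The first sentence follows from $HQ=\Gamma H$. Let $x_1,x_2$ be positions of tiles of type $1$, and suppose that $z=x_2-x_1=w+t$, where $w\in E(H)$ and $|t|<\eps$. By \eqref{eq-equiv}, for a.e.\ $u$ in a fixed ball about the origin,
\[
H(u)+a(x_2)=H(u+t+x_1+w)=H(u+t)+a(x_1)+\Lam w .
\]
If $\eps$ is small, Lemma~\ref{lem-per} gives $z\in E(H)$ and $a(z)=\Lam z$. Let $E'\subset E(H)$ be the span of these $z$. The positions of tiles of type $1$ are relatively dense. Those within a given distance of $E(H)$ can be split into finitely many sets of diameter less than $\eps$ modulo $E(H)$, and each of these sets lies in a coset of $E'$. So $E(H)$ is within a bounded distance of $E'$, that is, $E'=E(H)$.
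\end{proof}

\subsection{Conjugate coordinates}\label{sub-conj}

Fix an eigenvalue $\lam$ of $Q$, and let $E_\lam\subset\R^d$ be the real generalized eigenspace of $\{\lam,\bar\lam\}$. The map $\ell\mapsto\ell\circ Q$ acts on the complex space of real-linear maps $\ell:\R^d\to\C$. Its generalized eigenspace for $\lam$ has dimension $m(\lam)$. Let $Y\ne\{0\}$ be an invariant subspace of this generalized eigenspace, and let $Y^\perp\subsetneq\R^d$ be the common kernel of its elements.

Let $\sigma:\C\to\K$ be an isomorphism of abstract fields, and put $\gamma=\sigma(\lam)$. We assume one of the following:
\begin{itemize}
\item[(A)] $\K=\C_p$ and $|\gamma|>1$;
\item[(B)] $\K=\C$ and $|\gamma|>|\lam|$;
\item[(C)] $\K=\C$, $|\gamma|=|\lam|$, and neither $\gamma/\lam$ nor $\gamma/\bar\lam$ is a root of unity.
\end{itemize}
Choose a basis $\ell_1,\ldots,\ell_m$ of $Y$ such that $\ell_i\circ Q-\lam\ell_i$ is a combination of $\ell_1,\ldots,\ell_{i-1}$, and put $a=(\sigma\circ\ell_1,\ldots,\sigma\circ\ell_m)$. The kernel of $a$ is $Y^\perp$, and $aQ=\Gamma a$, where $\Gamma$ is lower triangular with $\gamma$ on the diagonal. We thus obtain $G$ and $H$ as in Section~\ref{sub-lift}.

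\begin{prop}\label{prop-inv}
There is an invariant subspace $V\subset E_\lam$, with $V\not\subset Y^\perp$, such that $H(\cdot+v)=H$ a.e.\ for all $v\in V$.
\end{prop}

To prepare for the proof, we attach a germ to each point $(x,y)\in G$. Take $\delta>0$ such that distinct points of $G(x)$ are more than $3\delta$ apart, and then $n$ such that the lifts of level $-n$ have diameter less than $\delta$. Let $U_{x,y}$ be the union of the tiles of level $-n$ whose lifts contain $(x,y)$, and let $\chi_{x,y}$ be the germ of its indicator function at $x$. This germ is non-zero. It does not depend on $\delta$ or $n$, since it is the germ of the indicator function of $\{|H-y|<\delta\}$. For $x'$ close to $x$, the germ of $\one_{U_{x,y}}$ at $x'$ equals
\begin{equation}\label{eq-sum}
\sum\bigl\{\chi_{x',y'}:\ y'\in G(x'),\ |y'-y|<\delta\bigr\}.
\end{equation}
Proposition~\ref{prop-pin} applies to $U_{x,y}$ after rescaling by $Q^n$. We will need the following lemma, which is proved in Section~\ref{sub-branch}.

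\begin{lemma}\label{lem-branch}
Let $W$ be an invariant subspace, $O$ a convex open subset of a coset of $W$, and $b:O\to\K^m$ a continuous function with graph in $G$. Suppose that $W$ is a fault space of $\chi_{x,b(x)}$ for every $x\in O$. Then $b$ is constant along $W\cap E_\lam$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop-inv}]
{\em Step 1: every $\chi_{x,y}$ is $Y^\perp$-negligible.} Take $\Phi$ and $P$ from Proposition~\ref{prop-split}, for the subspace $Y^\perp$, an operator $D_0=\partial_v$ with $v\notin Y^\perp$, and $s_0=K$. Consider the tiles $T\in\Tk$ which meet $Q^nx+B_1$. Their indicator functions add up to $1$ on this ball, so the sum is annihilated by $D_0$. Let $\delta$ be as above. For large $n$, the second coordinates of the points of each $\wh Q^{-n}\wh T$ are within $\delta$ of a single point of $G(x)$. Let $C$ be the set of tiles for which this point is $y$. If $T\in C$ and $T'\notin C$, then
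\[
|a(x(T)-x(T'))|\ge\delta\,\|\Gamma^{-n}\|^{-1}-O(1).
\]
The right-hand side tends to infinity, whereas $a$ takes finitely many values on $\Phi+Y^\perp$. So $P(\chi_{x,y}\circ Q^{-n})=0$ for all large $n$, and Lemma~\ref{lem-germ}(i) applies.

{\em Step 2: the smallest fault space.} Let $W$ be an invariant subspace of the least dimension for which some $\chi_{x,y}$ is $W$-essential. Call $y\in G(x)$ an \emph{essential value} at $x$ if $\chi_{x,y}$ is $W$-essential; in this case $W$ is a fault space of $\chi_{x,y}$. By Step~1, $W\not\subset Y^\perp$. The functionals in $Y$ vanish on the real generalized eigenspaces other than $E_\lam$, so $V:=W\cap E_\lam$ is not contained in $Y^\perp$.

Let $k\ge1$ be the largest number of essential values at a point, and let $\Omega$ be the set of points with exactly $k$ essential values. Let $x\in\Omega$, and let $\delta$ be small. By Proposition~\ref{prop-pin}(i) and \eqref{eq-sum}, every $x'\in x+W$ close to $x$ has an essential value within $\delta$ of each essential value at $x$. Hence $x'\in\Omega$, and there are no other essential values at $x'$. Thus $\Omega$ meets each coset of $W$ in a relatively open set, on which the essential values are locally given by $k$ continuous functions. By Lemma~\ref{lem-branch}, these functions are locally constant along $V$.

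{\em Step 3: the singularities do not end.} We claim that $\Omega+V=\Omega$, and that the essential values are the same at $x\in\Omega$ and at $x+v$, for $v\in V$. In view of Step~2, it suffices to prove this when $x+sv\in\Omega$ for $0\le s<1$. The essential values $y_1,\ldots,y_k$ at these points do not depend on $s$, so they belong to $G(x+v)$. By \eqref{eq-sum}, for $s$ close to $1$, the germ of $\one_{U_{x+v,y_i}}$ at $x+sv$ is the sum of exactly one essential germ and of negligible ones. So it is essential. Negligibility is an open condition, hence $\chi_{x+v,y_i}$ is essential, and the claim follows.

{\em Step 4: conclusion.} We have $Q\Omega=\Omega$, so $\Omega$ meets $\Int A_1$. By \eqref{eq-equiv} it meets every tile of type $1$. Thus $\Omega$ is relatively dense and, being invariant under $Q^{-1}$, it is dense. Let $x$ and $x+v$ be generic, with $v\in V$. Choose $x_n\in\Omega$ tending to $x$, and essential values $y_n$ at $x_n$. By Step~3, $y_n\in G(x_n)\cap G(x_n+v)$. Therefore $y_n$ converges both to $H(x)$ and to $H(x+v)$.
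\end{proof}

\subsection{Continuous branches}\label{sub-branch}

In cases (A) and (B), Lemma~\ref{lem-branch} is easy. In case (C), rescaling rotates the derivative of $b$ through an irrational angle. A non-zero derivative would therefore produce uncountably many limiting slopes, and we will see that only countably many are possible.

\begin{proof}[Proof of Lemma~\ref{lem-branch}]
In case (A) the function $b$ is constant, since $\C_p$ is totally disconnected. So let $\K=\C$, and put $V=W\cap E_\lam$. The functions $b^{(n)}=\Gamma^n\circ b\circ Q^{-n}$ are continuous on $Q^nO$, and their graphs lie in $G$. The image under $b^{(n)}$ of a segment of length at most one is connected, and it is covered by $K$ sets of bounded diameter. So its diameter is at most a constant $C_0$. Applying this to $b^{(n+l)}$, we get
\begin{equation}\label{eq-mod}
|b^{(n)}(x)-b^{(n)}(x')|\le C_0\|\Gamma^{-l}\|\bigl(1+|Q^l(x-x')|\bigr),\qquad n,l\ge0 .
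\end{equation}
In particular, the functions $b^{(n)}$ are uniformly equicontinuous. In case (B) we conclude by taking $n=0$, $x-x'\in V$, and $l\to\infty$.

From now on assume (C), and suppose that the lemma fails. Let $b_i$ be the first coordinate of $b$ which is not constant along $V$. Choose invariant subspaces $V'\subset V''\subset V$, with $V''/V'$ irreducible, such that $b_i$ is constant along $V'$ but not along $V''$. Identify $V''/V'$ with $\R$ or $\C$ so that $Q$ acts as multiplication by $\lam$, and write $[v]$ for the class of $v\in V''$. Since $\Gamma$ is triangular,
\begin{equation}\label{eq-scale}
b^{(n)}_i(Q^nx+v)-b_i^{(n)}(Q^nx)=\gamma^n\bigl(b_i(x+Q^{-n}v)-b_i(x)\bigr),\qquad v\in V''.
\end{equation}

{\em Step 1: the derivative.} Let $x$ range over a compact subset of $O$, and let $v\in V''$ be small, with $[v]\ne0$. Choose $n$ with $|\lam|^{-n-1}<|[v]|\le|\lam|^{-n}$, and $v'\in V''$ of bounded norm with $[v']=\lam^n[v]$. Then $b_i(x+v)=b_i(x+Q^{-n}v')$. So \eqref{eq-scale} and \eqref{eq-mod} give
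\[
|b_i(x+v)-b_i(x)|=O(|\gamma|^{-n})=O(|[v]|).
\]
Thus $b_i$ is Lipschitz along $V''$. By Rademacher's theorem it has a derivative $L(x):V''/V'\to\C$ for a.e.\ $x\in O$, with respect to Lebesgue measure on the coset of $W$. The function $L(x)$ is bounded and measurable, and it is non-zero on a set of positive measure.

Since $G(x)$ is finite, there is $\delta_0>0$ such that $L(x)\ne0$ on a subset of positive measure of
\[
O_0=\{x\in O:\ |y-b(x)|\ge\delta_0\mbox{ for all }y\in G(x)\setminus\{b(x)\}\}.
\]
The Lebesgue differentiation theorem holds for the sets $x+Q^{-n}(B_R\cap W)$, $n\to\infty$; see \cite[Ch.~I]{Stein}. Fix a point $x$ with $L(x)\ne0$ which is, in this sense and for every $R$, a Lebesgue point of $L$ and a density point of $O_0$.

Write $L(x)\zeta=c_1\zeta+c_2\bar\zeta$, with $c_2=0$ if $\lam$ is real. By (C), the sequence of maps
\[
\zeta\mapsto\gamma^nL(x)(\lam^{-n}\zeta)=c_1(\gamma/\lam)^n\zeta+c_2(\gamma/\bar\lam)^n\bar\zeta
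\]
has uncountably many limit points. Let $L_\infty$ be any of them. We will prove the following.

\smallskip
\noindent{\bf Claim.} {\em There are $z_1,\ldots,z_r\in M$ whose span contains $V''$, and a real-linear function $\Lam$ on this span, such that $\Lam z_j=a_i(z_j)$ for all $j$ and $\Lam v=L_\infty[v]$ for $v\in V''$.}
\smallskip

\noindent The tuple $(z_1,\ldots,z_r)$ determines $L_\infty$, and $M$ is countable. So the claim gives the desired contradiction.

{\em Step 2: a limiting configuration.} For $w\in Q^n(O-x)$ put
\[
\beta^{(n)}(w)=b^{(n)}(Q^nx+w)-b^{(n)}(Q^nx).
\]
Start from a subsequence which defines $L_\infty$, and refine it so that $\beta^{(n)}$ converges locally uniformly to a uniformly continuous function $\beta:W\to\C^m$. By \eqref{eq-scale} and the choice of $x$, the derivatives of $\beta_i^{(n)}$ along $V''$ converge to $L_\infty$ locally in $L^1$. Hence
\begin{equation}\label{eq-aff}
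\beta_i(w+v)=\beta_i(w)+L_\infty[v],\qquad w\in W,\ v\in V''.
\end{equation}

Put $y=b(x)$, define $U_{x,y}$ using some $\delta<\delta_0/2$, and apply Proposition~\ref{prop-pin}(ii) to it. For each large $n$ we get a family of tiles of $\Tk$ inside $Q^nU_{x,y}$, with positions in $K_1$ cosets of $W$. It covers the points $Q^nx'$, for all $x'\in O$ in a fixed neighbourhood of $x$. If such a tile $T$ contains $Q^nx'$, then $\wh Q^{-n}\wh T$ contains a point $(x',y')$ with $|y'-y|<\delta$. When $x'\in O_0$ is close to $x$, this forces $y'=b(x')$.

Let $\Zk_n$ consist of those sets $\wh T-\wh Q^n(x,y)$, with $T$ in this family, which meet the graph of $\beta^{(n)}$. As $x$ is a density point of $O_0$, they cover this graph over a subset of $W$ which becomes dense in every ball as $n\to\infty$. Along a further subsequence, $\Zk_n$ converges locally to a family $\Zk$ of sets of the form $\wh A_j+(z,\xi)$, with the following properties:
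\begin{itemize}
\item[(a)] the tiles $A_j+z$ have disjoint interiors; each member of $\Zk$ meets the graph of $\beta$, and together they cover it;
\item[(b)] the vectors $z$ lie in finitely many cosets of $W$;
\item[(c)] the vectors $(z,\xi)$ lie in at most $K$ cosets of $\wh M=\{(u,a(u)):u\in M\}$.
\end{itemize}
For (b), note that the $K_1$ cosets are at a bounded distance from $W$, so we can make them converge. For (c), take any $K+1$ members of $\Zk$. Up to a common translation, they are limits of lifts of $K+1$ tiles of $\Tk$ at bounded mutual distances. For a fixed large $l$, two of these tiles belong to the same patch $\om^l(T)$, $T\in\Tk$. The difference of their lifted positions then lies in a fixed finite subset of $\wh M$, and this persists in the limit.

{\em Step 3: recurrence.} A vector $v\in V''$ acts on pairs $(\beta,\Zk)$, by translating both the graph of $\beta$ and the family $\Zk$ by $-(v,\beta(v))$. The orbit closure $X$ of our pair, under local convergence, is a compact metrizable space. All its points satisfy \eqref{eq-aff} and (a)--(c), the last one by the argument just given. Let $X_\rho$ be the closed set of pairs for which a single member of $\Zk$ contains the graph of $\beta$ over a ball of $W$ of radius $\rho$, centred within distance one of the origin. By (a) and Baire's theorem, $X=\bigcup_{k\ge1}X_{1/k}$. So some $X_\rho$ has positive measure for a $V''$-invariant probability measure on $X$. By the ergodic theorem there is a pair, still denoted $(\beta,\Zk)$, whose orbit visits $X_\rho$ along a set $I\subset V''$ of positive upper density.

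For $v\in I$, let $\wh A_{j_v}+(z_v,\xi_v)\in\Zk$ contain the graph of $\beta$ over a ball of radius $\rho$ centred within distance one of $v$. The vectors $z_v-v$ are bounded. We will repeatedly split $I$ into finitely many parts and keep a part of positive upper density. In this way, by (b) and (c), we arrange that $j_v=j$ is constant and that
\[
z_v-z_{v'}\in M\cap W,\qquad \xi_v-\xi_{v'}=a(z_v-z_{v'})\qquad (v,v'\in I).
\]
We also arrange that the graphs of all the functions
\[
f_v(u)=\beta(z_v+u)-\xi_v
\]
lie in $\wh A_j$ over one and the same open ball of the coset $W-z_v$. These functions are equicontinuous, and together they take at most $K$ values at each point of the ball. Choose a point $u_0$ at which the number of values is maximal. Functions which differ at $u_0$ remain different on a fixed neighbourhood of $u_0$. By maximality, functions which agree at $u_0$ agree on that neighbourhood. So we can arrange that all the $f_v$ coincide there; let $f$ be their $i$-th coordinate. Finally, we arrange that all the differences $z_v-z_{v'}$ are within $\eps$ of $V''$, with $\eps$ given by Lemma~\ref{lem-per} for $f$ at $u_0$.

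Let $z=z_v-z_{v'}=v''+t$, where $v''\in V''$ and $|t|<\eps$. By \eqref{eq-aff}, for $u$ near $u_0$,
\[
f(u+t)=\beta_i(z_v+u-v'')-(\xi_{v'})_i=f(u)+a_i(z)-L_\infty[v''].
\]
Also by \eqref{eq-aff}, $V''\subset E(f)$, and the slope $\Lam$ of $f$ equals $L_\infty[\,\cdot\,]$ on $V''$. So Lemma~\ref{lem-per} gives $z\in E(f)$ and $\Lam z=a_i(z)$. A linear functional which vanishes on all such $z$ is bounded on $I$. Since $I$ has positive upper density, the functional vanishes on $V''$. Hence the span of these $z$ contains $V''$. This proves the claim and the lemma.
\end{proof}

\subsection{The Perron condition}

\begin{theorem}\label{th-Perron}
If a non-degenerate map $Q$ is the expansion of a tile-substitution, primitive or not, then $Q$ is a Perron map.
\end{theorem}

\begin{proof}
Passing to a power, we may assume that the substitution is centred. Let $\lam$ be an eigenvalue. We first show that
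\begin{equation}\label{eq-mult}
m(\gamma)\ge m(\lam)\quad\mbox{in cases (B) and (C).}
\end{equation}
Let $Y_0$ be the whole generalized eigenspace of functionals for $\lam$. For $\ell\in Y_0$, define $H_\ell$ by \eqref{eq-H}, with $\sigma\circ\ell$ in place of $a$. The map $\ell\mapsto H_\ell$ is $\sigma$-semilinear, and $H_{\ell\circ Q}=H_\ell\circ Q$. Put $W_0=\{0\}$. Given an invariant subspace $Y_{k-1}\ne\{0\}$ of $Y_0$, let $W_k$ be the largest subspace along which all the $H_\ell$, $\ell\in Y_{k-1}$, are affine, and let $\Lam_\ell:W_k\to\C$ be their slopes. Define
\[
Y_k=\{\ell\in Y_{k-1}:\ \ell|_{W_k}=0\}.
\]
By Proposition~\ref{prop-inv}, $Y_k\ne Y_{k-1}$, so the process ends with some $Y_k=\{0\}$. By Lemma~\ref{lem-span}, $\Lam_\ell$ agrees with $\sigma\circ\ell$ on a spanning subset of $W_k$. Hence $\Lam_\ell=0$ if and only if $\ell\in Y_k$. Applying this at the previous step, we see that $W_{k-1}\subset W_k$ and that $\Lam_\ell$ vanishes on $W_{k-1}$. Also $\Lam_{\ell\circ Q}=\Lam_\ell\circ Q$. So $\ell\mapsto\Lam_\ell$ is a semilinear injection of $Y_{k-1}/Y_k$ into the generalized $\gamma$-eigenspace of functionals on $W_k/W_{k-1}$. Adding up the dimensions, we obtain \eqref{eq-mult}.

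If $\lam$ were transcendental, some automorphism $\sigma$ of $\C$ would take it to a number of modulus greater than $\|Q\|$, contrary to \eqref{eq-mult}. So $\lam$ is algebraic. If it is not an algebraic integer, then its minimal polynomial has a root of absolute value greater than one in some $\C_p$. There is then an isomorphism $\sigma:\C\to\C_p$ satisfying (A). In this case $\Lam=0$, so $E(H)\subset Y^\perp$ by Lemma~\ref{lem-span}, contrary to Proposition~\ref{prop-inv}.

Finally, let $\gamma$ be a conjugate of $\lam$ with $|\gamma|\ge|\lam|$. If $\gamma\in\{\lam,\bar\lam\}$, then $m(\gamma)=m(\lam)$. Otherwise $\gamma=\sigma(\lam)$ for an automorphism $\sigma$ of $\C$, and (B) or (C) holds because $Q$ is non-degenerate.
\end{proof}

\begin{cor}\label{cor-int}
The eigenvalues of the expansion map of any substitution tiling are algebraic integers.
\end{cor}

\begin{proof}
Apply Theorem~\ref{th-Perron} to a non-degenerate power.
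\end{proof}

This answers the question in \cite[Section~5]{LS}, and the corresponding hypothesis can be deleted from Theorem~5.3(ii), Corollaries~5.4 and~5.6, and Proposition~6.6 of that paper. By \cite[Theorem~2.4]{LW}, a power of the expansion of any primitive substitution Delone $\kappa$-set is the expansion of a substitution tiling. So Theorem~\ref{th-Perron} and Corollary~\ref{cor-int} hold for these sets too, whether or not they are representable by tiles.

\section{Finite local complexity and rigidity}\label{sec-FLC}

\begin{theorem}\label{th-FLC}
Let $\om$ be a primitive tile-substitution whose expansion $Q$ is non-degenerate and has simple, pairwise conjugate eigenvalues. Then the prototiles have FLC.
\end{theorem}

We may again assume that $\om$ is centred, since this only requires passing to a power and translating a prototile. The first step is to show that each eigen-coordinate of a return vector determines all the others.

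\begin{lemma}\label{lem-return}
Under the assumptions of Theorem~\ref{th-FLC}, no non-zero vector of $\Xi(\Tk)$ lies in a proper invariant subspace.
\end{lemma}

\begin{proof}
Let $\lam$ be an eigenvalue of the least modulus, and let $\ell\ne0$ satisfy $\ell\circ Q=\lam\ell$. The space $E_\lam$ has no proper non-zero invariant subspaces, so we may assume that $E_\lam\ne\R^d$. For each eigenvalue $\gamma\notin\{\lam,\bar\lam\}$, choose an automorphism $\sigma_\gamma$ of $\C$ taking $\lam$ to $\gamma$. It satisfies (B) or (C). Let $H=(H_\gamma)_\gamma$ be the function associated with $a=(\sigma_\gamma\circ\ell)_\gamma$ in Section~\ref{sub-lift}, and let $\Lam=(\Lam_\gamma)_\gamma$ be its slope on $E(H)$.

Proposition~\ref{prop-inv}, with $Y=\C\ell$, shows that each $H_\gamma$ is invariant along $E_\lam$. So $E_\lam\subset E(H)$, and $\ell$ does not vanish on $E(H)$. By Lemma~\ref{lem-span}, $\Lam_\gamma\ne0$ and $\Lam_\gamma\circ Q=\gamma\Lam_\gamma$. Thus every eigenvalue of $Q$ occurs on $E(H)$. The eigenvalues are simple, so $E(H)=\R^d$. Now $H$ is an affine function, and \eqref{eq-equiv} gives
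\begin{equation}\label{eq-rank}
\Lam_\gamma(z)=\sigma_\gamma(\ell(z))\quad\mbox{for all }z\in\Xi(\Tk).
\end{equation}
Up to scalars, $\ell$, $\bar\ell$ and the $\Lam_\gamma$ are all the eigenfunctionals of $Q$. A proper invariant subspace lies in the kernel of one of them. By \eqref{eq-rank}, if one of them vanishes at $z\in\Xi(\Tk)$, then all of them do, and $z=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-FLC}]
First we show that, if $U$ is the union of the tiles of any patch $\Pk$, then a fault space $W$ of a germ of $\one_U$ is either $\{0\}$ or $\R^d$. Suppose that $W\ne\{0\}$. In Proposition~\ref{prop-pin}(ii), the number of tiles needed to cover $Q^nO$ then tends to infinity. So there are two distinct tiles of the same type, with positions in the same coset of $W$, which belong to the same patch $\om^n(T)$, $T\in\Pk$. A translate of this patch occurs in $\Tk$. Hence $W$ contains a non-zero vector of $\Xi(\Tk)$, and $W=\R^d$ by Lemma~\ref{lem-return}.

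Now suppose that the prototiles do not have FLC. Then there are tilings $\Sk_k$, with tiles $S_1^{(k)},S_2^{(k)}$ containing the origin, such that the vectors $x(S_1^{(k)})-x(S_2^{(k)})$ are all distinct. Pass to a subsequence along which the tiles of $\Sk_k$ meeting $B_1$ are $S_1^{(k)},\ldots,S_s^{(k)}$, with fixed types and convergent positions $x_j^{(k)}$. We may assume that each sequence $x_j^{(k)}-x_{j'}^{(k)}$ is either constant or has no repeated terms. The first alternative defines an equivalence relation on the indices, under which $1$ and $2$ are not equivalent. Let $U_k$ be the union of the tiles $S_j^{(k)}$ with $j$ equivalent to $1$. The limiting tiles form a patch; let $U$ be the corresponding union for this patch. The origin lies in the closure of the interior of both limiting tiles $S_1$ and $S_2$. So the germ of $\one_U$ at the origin is not constant.

Take $\Phi$, $P$ and $\rho$ from Proposition~\ref{prop-split}, for $W=\{0\}$, $D_0=\partial_1$ and $s_0=K$. Fix $n$ with $B_1\subset Q^nB_1$. The positions of a tile of $\om^n(S_j^{(k)})$ and a tile of $\om^n(S_{j'}^{(k)})$ differ by $Q^n(x_j^{(k)}-x_{j'}^{(k)})$ plus an element of a finite set that does not depend on $k$. If $j$ and $j'$ are not equivalent and $k$ is large, this difference is not in $\Phi$. Hence $P\one_{Q^nU_k}=0$ on $B_\rho$. Letting $k\to\infty$, we get $P\one_{Q^nU}=0$ on $B_\rho$.

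This holds for all large $n$, so the germ of $\one_U$ at the origin is $\{0\}$-negligible, by Lemma~\ref{lem-germ}(i). By the first paragraph, its fault space is $\R^d$. Then Lemma~\ref{lem-germ}(ii), in which $J$ must be the empty product, says that the germ is constant. This is a contradiction.
\end{proof}

Lee and Solomyak \cite{LS12} considered repetitive primitive substitution tilings with FLC, whose expansion is diagonalizable and has conjugate eigenvalues of equal multiplicity. They proved that such tilings are rigid (in the sense of \cite[Section~6]{LS}), and that the four conditions below are equivalent for them. In \cite{LS} the FLC assumption was replaced by rigidity and recognizability. By Theorem~\ref{th-FLC}, for non-degenerate expansions of multiplicity one none of these assumptions is needed.

\begin{cor}\label{cor-Pisot}
Let $\Tk$ be a repetitive primitive substitution tiling whose expansion $Q$ is non-degenerate and has simple, pairwise conjugate eigenvalues. Then $\Tk$ has FLC, it is rigid, and the following are equivalent:
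\begin{itemize}
\item[(i)] the tiling dynamical system has a relatively dense set of eigenvalues;
\item[(ii)] the tiling dynamical system is not weakly mixing;
\item[(iii)] the eigenvalues of $Q$ form a Pisot family;
\item[(iv)] $\Xi(\Tk)$ is a Meyer set.
\end{itemize}
\end{cor}

\section{Tilings of infinite local complexity. Examples.}\label{sec-ex}

The following construction is modelled on Kenyon's example \cite{Ken92} and its modification in \cite[Section~6]{LS}: we form a product substitution and slide one of its columns.

\begin{prop}\label{prop-skew}
Let $V$ be a proper non-zero invariant subspace of an expansive map $Q$. Suppose that $Q_1=Q|_V$ and the quotient map $Q_2$ on $\R^d/V$ are expansions of centred tile-substitutions, and that $Q_1$ has an eigenvalue $\lam$ with $|\lam|\ge3$. Then $Q$ is the expansion of a centred tile-substitution whose tiling does not have FLC.
\end{prop}

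\begin{proof}
Identify $\R^d/V$ with $V^\perp$. Let $A_i$ and $\Dk_{ij}$ be the prototiles and digits for $Q_1$, and let $A'_k$, $\Dk'_{kl}$ and $\Tk'$ be the prototiles, digits and tiling for $Q_2$. Mark one digit in one of the sets $\Dk'_{kl}$, other than $0\in\Dk'_{11}$. Let $\wtil\Dk_{kl}$ be obtained from $\Dk'_{kl}$ by adding a vector $s\in V$, to be chosen later, to the marked digit. Let $\wtil A_k\subset\R^d$ be the non-empty compact sets with $Q\wtil A_l=\bigcup_k(\wtil A_k+\wtil\Dk_{kl})$.

The set $\wtil A_k$ projects onto $A'_k$. Call $u\in A_k'$ generic if it avoids the boundaries of the subtiles of all levels. Over such a point $\wtil A_k$ has a single point, and these points are dense in $\wtil A_k$. By compactness, the fibres of $\wtil A_k$ over points near $u$ are close to that single point. It follows that $A_i+\wtil A_k$ is the closure of its interior, and that its generic fibres are translates of $A_i$. The sets $A_i+\wtil A_k$ satisfy \eqref{eq-til} with the digits $\Dk_{ij}+\wtil\Dk_{kl}$, and the pieces have disjoint interiors, as one sees on generic fibres. The substitution matrix is a tensor product of primitive matrices. The origin is a generic point of $A'_1$ and belongs to $\wtil A_1$. So this tile-substitution is centred; let $\Tk$ be its tiling.

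The position of a tile $T'\in\Tk'$ is a finite sum $\sum_nQ_2^nu_n$, where $u_n$ is the digit which locates the $n$-th ancestor of $T'$ inside its parent (the $0$-th ancestor being $T'$). Let $p_{T'}(X)$ be the sum of $X^n$ over those $n$ for which $u_n$ is marked. Let $M_0$ be the countable group generated by all the sets $Q^n\Dk_{ij}$ and $Q^n\Dk'_{kl}$, $n\ge0$; it does not depend on $s$. The tiles of $\Tk$ over $T'$ cover $V+T'$, and their positions lie in $p_{T'}(Q_1)s+M_0$. We choose $s$ so that $q(Q_1)s\notin M_0$ for all $q\in\Z[X]$ with $q(Q_1)\ne0$. This excludes only countably many proper affine subspaces of $V$.

Since $V^\perp$ is connected, $\Tk'$ has two intersecting tiles such that $u_0$ is marked for exactly one of them. Their $n$-th substitutions contain intersecting tiles $T_n'$ and $T''_n$. The polynomial $q_n=p_{T'_n}-p_{T''_n}$ has coefficients in $\{0,\pm1\}$ and degree at least $n$. Hence $|q_n(\lam)|\to\infty$, and the vectors $q_n(Q_1)s$ lie in infinitely many cosets of $M_0$. Over $T'_n$ and $T''_n$ there are intersecting tiles of $\Tk$, and their positions differ by an element of $q_n(Q_1)s+M_0$. So $\Tk$ does not have FLC.
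\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-main}]
Part (i) follows from Theorem~\ref{th-Perron}. Part (ii) follows from Theorem~\ref{th-FLC} and Proposition~\ref{prop-exist} in the Appendix.

We prove (iii) by induction on $d$. Take the eigenvalues of $Q$ in one conjugacy class, each of them once. This set is closed under complex conjugation, so it is the spectrum of $Q$ on an invariant subspace $V$. We have $V\ne\R^d$ because $Q$ is decomposable. The restriction $Q_1$ to $V$ is an indecomposable Perron map. The quotient $Q_2$ is also a Perron map, since all the positive multiplicities in one class have been lowered by one. Both maps are non-degenerate. By (ii) and the inductive hypothesis, $Q_1^n$ and $Q_2^n$ are expansions of centred tile-substitutions for a suitable large $n$. Now apply Proposition~\ref{prop-skew} to $Q^n$.
\end{proof}

\begin{example}
Let $Q$ be a non-degenerate expansive map of the plane. By Theorem~\ref{th-main}, a power of $Q$ is the expansion of a primitive substitution tiling without FLC if and only if both eigenvalues are real and their absolute values are Perron numbers. This is the case for the examples of Kenyon \cite{Ken92} and of Frank and Robinson \cite{FraRob}. In contrast, take $Q={\rm diag}(3+\sqrt2,\,3-\sqrt2)$. This map has two invariant lines along which one might expect faults. Nevertheless, the prototiles of every primitive tile-substitution with expansion $Q^n$ have FLC.
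\end{example}

\begin{example}\label{ex-Jordan}
Let $\lam=3-\sqrt2$, $\gamma=3+\sqrt2$, and
\[
Q=\begin{pmatrix}\lam&1&0&0\\0&\lam&0&0\\0&0&\gamma&0\\0&0&0&\gamma\end{pmatrix}.
\]
This is a non-degenerate decomposable Perron map, so a power of it is the expansion of a repetitive substitution tiling. However, no power of $Q$ is the expansion of a substitution tiling with FLC (compare \cite{Kwa}). All powers of $Q$ have the same Jordan structure, so it is enough to consider a centred substitution with expansion of this form. If its tiling has FLC, then $a$ is bounded on the differences of positions of intersecting tiles, and $G$ is the graph of a continuous function. Every $\chi_{x,y}$ is then equal to $1$, so the proof of Proposition~\ref{prop-inv} gives $V=E_\lam$. In the proof of Theorem~\ref{th-Perron} we get $Y_1=\{0\}$, so $\ell\mapsto\Lam_\ell$ is injective on $Y_0$. There is no Jordan block at $\gamma$, hence $\Lam_\ell\circ Q=\gamma\Lam_\ell$. This forces $\ell\circ Q=\lam\ell$ for all $\ell\in Y_0$, which is false.
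\end{example}

Our classification is up to powers, and we do not decide which individual powers occur. In particular, the proof of Lemma~\ref{lem-branch} breaks down when $\gamma/\lam$ is a root of unity.

\medskip
\noindent{\bf Question.} {\em Must the expansion of a primitive substitution tiling be a Perron map even when it is degenerate? For instance, is there a primitive substitution tiling of the plane with expansion $x\mapsto\sqrt2\,x$?}
\medskip

By \cite{KS}, a repetitive tiling of this kind could not have FLC.

\section{Appendix}

Here we supply the existence statement needed in Theorem~\ref{th-main}(ii). For planar similarities it is due to Kenyon \cite{Ken96}. The idea of working with lattice points near a Lipschitz graph goes back to \cite{Thur,Ken96}, and local patterns are used as types in the same way as in \cite{Sol}.

\begin{prop}\label{prop-exist}
If $Q$ is an indecomposable Perron map, then some power of $Q$ is the expansion of a centred tile-substitution.
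\end{prop}

\begin{proof}
Let $A$ be the companion matrix of the minimal polynomial of the eigenvalues, acting on $\R^N$. There is an invariant splitting $\R^N=E\oplus E'$, with projections $\pi,\pi'$, such that $(E,A|_E)$ can be identified with $(\R^d,Q)$. By the Perron condition, $\|A^n|_{E'}\|\,\|Q^{-n}\|\to0$. Let $\mathcal L=c\Z^N$, with $c>0$ small. Fix a rounding map $\lfloor\cdot\rfloor:\R^N\to\mathcal L$ which commutes with translations by $\mathcal L$ and changes each of the two projections by at most $1/4$.

Call a set $Z\subset\mathcal L$ \emph{admissible} if every point of $E$ is within $r_0=3+\sqrt d$ of $\pi Z$, and
\[
|\pi(y-y_1)|\ge\max\{1,|\pi'(y-y_1)|\}\quad\mbox{for distinct }y,y_1\in Z .
\]
For example, rounding the lattice $2\Z^d\subset E$ gives an admissible set. For an admissible $Z$, put $\varphi(x)=\max\{0,r_0+1-|x|\}$ and
\[
g_Z(x)=\frac{\sum_{y\in Z}\varphi(x-\pi y)\,\pi'y}{\sum_{y\in Z}\varphi(x-\pi y)} .
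\]
The Lipschitz constant of $g_Z:E\to E'$ is bounded independently of $Z$. Fix $n$ such that $\|Q^{-n}\|\le1/2$ and $g'_Z=A^n\circ g_Z\circ Q^{-n}$ is $\frac12$-Lipschitz for all admissible $Z$.

We now produce a new admissible set by a local rule. The \emph{candidates} of $y\in Z$ are the points $Q^n\pi y+k$, where $k\in\Z^d$ and $|k|\le r_1:=\|Q^n\|r_0+\sqrt d$. Go through these vectors $k$ in a fixed order, starting with $k=0$. At each step, accept all the candidates with the given $k$ which are at distance at least $2$ from those accepted at earlier steps. Candidates with the same $k$ are at least $2$ apart. So the accepted points are $2$-separated, and every point of $E$ is within $2+\sqrt d$ of one of them. An accepted candidate $x$ of $y$ gives the \emph{child} $\lfloor x+g'_Z(x)\rfloor$ of $y$. Every point has a child. The set of all children is admissible, because $|x-x_1|-\frac12\ge\frac12|x-x_1|+\frac12\ge1$ when $|x-x_1|\ge2$.

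Call $\{y_1-y:\ y_1\in Z,\ |\pi(y_1-y)|\le r\}$ the \emph{$r$-pattern} of $y$. For each $r$ there are finitely many $r$-patterns. There is $r_2$ such that the $r_2$-pattern of $y$ determines the vectors $y'-A^ny$, for all children $y'$ of $y$. Put $r=2(r_1+r_2)+1$. If the $\pi$-images of two children are within $r$ of each other, then those of their parents are within $(r+2r_1+1)/2=r-r_2$. So the $r$-pattern of $y$ also determines the $r$-patterns of its children. We take the $r$-patterns as types. Let $\Dk_{ij}$ consist of the vectors $\pi(y'-A^ny)$, where $y'$ runs over the children of type $i$ of a point $y$ of type $j$.

Let $X_j\subset E$ be the non-empty compact sets with $Q^nX_j=\bigcup_i(X_i+\Dk_{ij})$. All the generations of descendants of $Z$ are admissible. Hence the locally finite family of the sets $\pi y+X_j$, where $y\in Z$ and $j$ is the type of $y$, has a dense union, and so it covers $E$. Thus some $X_j$ has non-empty interior. The sets $A_j=\overline{\Int X_j}$ satisfy the same equations. Discard the empty ones, and restrict to a minimal non-empty set of the remaining types which is closed under substitution. On it, the matrix ${\sf S}=(\#\Dk_{ij})$ is irreducible.

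The $\pi$-images of the $l$-th descendants of a point are $1$-separated and lie in a translate of $Q^{nl}B_R$, for a fixed $R$. So the spectral radius of ${\sf S}$ is at most $|\det Q^n|$. On the other hand,
\[
|\det Q^n|\Vol(A_j)\le\sum_i{\sf S}(i,j)\Vol(A_i).
\]
Pairing with a positive right eigenvector of ${\sf S}$, we see that equality holds for all $j$. So the pieces of $Q^nA_j$ have disjoint interiors, and we have a tile-substitution with expansion $Q^n$. As explained in Section~\ref{sec-prelim}, it gives rise to a centred one.
\end{proof}

\end{document}
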